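\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,booktabs}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{setup}[thm]{Setup}
\newtheorem{notation}[thm]{Notation}
\newtheorem*{bigquestion}{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\wX}{\widehat{X}}
\newcommand{\wY}{\widehat{Y}}
\newcommand{\CA}{\mathrm{A}_{\mathrm{con}}}
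\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}

\begin{document}
\title{\textsc{Contractions and Nef Thickenings}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z$ be a connected projective subset of a klt variety $X$, with $-K_X$ nef on $Z$. We give a numerical condition which is necessary and sufficient for $Z$ to be, \'etale locally, a fibre of a contraction for which $-K_X$ is relatively big. The dimensions of $X$ and $Z$ are arbitrary, and the contraction may be birational or of fibre type. In the Calabi--Yau case the criterion says that $Z$ is a fibre of a birational morphism if and only if some scheme structure on $Z$ has nef conormal sheaf and positive multiplicity. This extends the criterion of Grauert and Artin from ample to nef, and so reaches contractions whose exceptional locus is not compact. The main tool is a Kawamata--Viehweg vanishing theorem on infinitesimal neighbourhoods, in which no morphism to a base is assumed to exist.
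\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns a connected projective subset $Z$ of an $n$-dimensional klt pair $(X,\Delta)$, such that $N:=-(K_X+\Delta)$ is nef on $Z$. The fibres of flopping and flipping contractions, of crepant resolutions, and of Mori fibre spaces all have this form. Once a contraction exists, much can be read off from its fibre. For birational contractions of curves, Donovan and Wemyss \cite{DW} show that the noncommutative deformations of $Z$ recover the locus over which the morphism is not an isomorphism. Their theory takes the morphism as its input, and here we address the question that comes before it.

\begin{bigquestion}
Is there a numerical test, on the infinitesimal neighbourhoods of $Z$, which decides whether $Z$ is a fibre of a contraction?
\end{bigquestion}

For curves on a surface, the test is the intersection matrix \cite{Grauert,Artin62}. What should take its place in higher dimension is an old problem; see \cite[\S1.5]{BW}. The classical answer, that some scheme structure on $Z$ should have ample conormal sheaf \cite{Grauert,Artin70}, only sees morphisms which are isomorphisms away from $Z$. It misses divisor-to-curve contractions, resolutions of non-isolated singularities, and all fibrations. We show that all of these are detected by replacing `ample' with `nef', and adding a single inequality.

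\subsection{Summary of Results}
A \emph{thickening} of $Z$ is an ideal $I\subset\cO_X$ with zero set $Z$. Let $D$ be the exceptional divisor of the blowup of $I$, and put $J:=\cO_D(-D)$. We call $I$ \emph{nef} if $J$ is nef, which holds whenever the conormal sheaf $I/I^2$ is nef. Set
\[
e(I):=J^{n-1}\cdot D,\qquad e(I;N):=(J+N)^{n-1}\cdot D.
\]
The first number is the multiplicity of $I$, in the sense that $\chi(\cO_X/I^k)=e(I)k^n/n!+O(k^{n-1})$. Our main result is the following.

\begin{thm}[=\ref{main}, contraction criterion]\label{main intro}
With $(X,\Delta)$ and $Z$ as above, the following are equivalent.
\begin{enumerate}
\item $Z$ has a nef thickening $I$ with $e(I;N)>0$.
\item $Z$ is a fibre of a contraction $f$ of an \'etale neighbourhood of $Z$, and $N$ is $f$-big.
\end{enumerate}
In this case $\mathbf{R}f_*\cO=\cO$, and $f$ is birational if and only if $e(I)>0$.
\end{thm}

The sign of $e(I;N)$ is the same for all nef thickenings, so any one of them decides the matter. It also computes the dimension of the base, by \ref{necessary}. Specialising gives a criterion for Calabi--Yau varieties of every dimension.

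\begin{cor}[=\ref{birational}]\label{CY intro}
Suppose that $X$ is klt and $K_X$ is numerically trivial on $Z$. Then $Z$ is a fibre of a birational contraction of an \'etale neighbourhood if and only if it has a nef thickening with $e(I)>0$.
\end{cor}

The proof is effective, with a bound that depends on nothing but the dimension.

\begin{thm}[=\ref{functions}]
If $I$ is a nef thickening with $e(I;N)>0$, then the ideal of the scheme-theoretic fibre contains $I^{\ell}$, where $\ell=4^nn$.
\end{thm}

These results rest on a vanishing theorem, which makes no assumption on the canonical class and holds whether or not a contraction exists.

\begin{thm}[=\ref{vanishing}]\label{vanishing intro}
Let $D$ be an effective divisor with connected projective support on a smooth quasi-projective $n$-fold $Y$. Let $\Lambda$ be a $\Q$-divisor such that $D+\{\Lambda\}$ has simple normal crossing support. If $-D$ and $\Lambda$ are nef on $D$, and $(\Lambda-D)^{n-1}\cdot D>0$, then
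\[
H^i\big(D,\cO_D(K_Y+\lceil\Lambda\rceil)\big)=0\quad\text{for all }i>0.
\]
\end{thm}

When $D$ has irreducible support, this follows at once from Kawamata--Viehweg vanishing. The content is that bigness is required on only \emph{one} component of $D$. This cannot be avoided in \ref{main intro}, since resolving a thickening creates components on which nothing is big.

\subsection{Comparing contraction criteria}
The table below places \ref{main intro} among the earlier criteria and conjectures.

\begin{center}\small
\begin{tabular}{llll}
\toprule
\textbf{Source}&\textbf{Setting}&\textbf{Test}&\textbf{Detects}\\
\midrule
\cite{Grauert,Artin62}&curves, $n=2$&intersection matrix&isomorphism off $Z$\\
\cite{Grauert,Artin70}&any $Z$, any $n$&ample thickening&isomorphism off $Z$\\
\cite{Reid}&$\PP^1$ in a CY 3-fold&nef conormal bundle&birational fibre\\
\cmidrule(l){1-4}
\cite{BW}, conjecture&curves in a CY 3-fold&deformation algebra&isomorphism off $Z$\\
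\cite{JKKV}, conjecture&surfaces in a CY 3-fold&shrinkability&birational fibre\\
\cmidrule(l){1-4}
\ref{main intro}&any $Z$, any $n$, $N$ nef&nef thickening&fibre with $N$ big\\
\bottomrule
\end{tabular}
\end{center}

Criteria for contracting along a given morphism are due to Artin \cite{Artin70} and Fujiki \cite{Fujiki}, and a criterion for smooth curves is due to Jim\'enez \cite{Jimenez}. The closest precursor of our hypothesis is the shrinkability condition of Jefferson--Katz--Kim--Vafa \cite{JKKV}; see also \cite[\S1]{KN}. It is the case of \ref{CY intro} in which $X$ is a smooth 3-fold and $I$ is the ideal of a divisor. In complex analysis, a relative of \ref{main intro} is Takayama's theorem \cite{Takayama} that a weakly 1-complete manifold with negative canonical bundle is holomorphically convex. There the convexity is metric rather than numerical, and the canonical bundle is strictly negative.

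None of our hypotheses is superfluous.

\begin{prop}[=\ref{fail 1}, \ref{fail 2}, \ref{fail 3}]
The subset $Z$ need not be a fibre of any morphism if one drops nefness of $I$, positivity of $e(I;N)$, nefness of $N$, or the klt condition.
\end{prop}

We do not give a procedure for finding a nef thickening, and the conjecture of \cite{BW} is not addressed here.

The method is as follows. Given a contraction, relative vanishing is proved using Kodaira's lemma, which supplies a section of $m\Lambda-L$ with $L$ ample. Without a contraction, we have no such section on the formal neighbourhood. Counting dimensions does give one on a finite thickening $qD$, whose order of vanishing is much smaller than $q$. This approximate section supplies ampleness on the log canonical places of $D_{\mathrm{red}}$, and we show that the remaining divisors contribute no cohomology. A doubling argument with log canonical thresholds then produces enough functions to cut out $Z$.

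Several ingredients are borrowed. Tie-breaking and non-vanishing come from the base-point-free theorem of Kawamata and Shokurov \cite[\S3]{KM}, and bounding a twist by the degree of a Hilbert polynomial is from \cite{Kollar}. The estimate along the dual graph in \ref{approx} is the usual one behind Izumi's theorem, as in \cite{BFJ}. Passing through a reducible divisor one jumping number at a time is also used, for instance, in \cite{HX}.

\subsection{Structure of the Paper}
In \S\ref{sec thick} we introduce nef thickenings, and prove that the criterion is necessary. In \S\ref{sec van} we construct approximate sections, and deduce vanishing and non-vanishing. These are used in \S\ref{sec main} to prove sufficiency. In \S\ref{sec def} we draw consequences for infinitesimal neighbourhoods and for noncommutative deformations, and \S\ref{sec ex} contains examples.

\subsection{Conventions}
The ground field is $\C$, and terminology for pairs follows \cite{KM}. For a prime divisor $T$ over $X$, the log discrepancy is written $A_{X,\Delta}(T)$, or $A_X(T)$ if $\Delta=0$. We abbreviate simple normal crossing to snc. A $\Q$-Cartier divisor is \emph{nef on} a projective subset if it has non-negative degree on each curve in that subset. Pullbacks are often suppressed in intersection numbers.

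The completion of $X$ along $Z$ is $\wX$. For a coherent sheaf $\cF$ we have $H^i(\wX,\cF)=\varprojlim H^i(\cF/I^k\cF)$, since the terms are finite dimensional.

\section{Nef Thickenings}\label{sec thick}

This section sets up the numerical invariants, and evaluates them when a contraction is known to exist. We also list the standard theorems that are needed later.

\subsection{Setup}
We work in two settings, the global one below and the smooth one of \ref{setup smooth}.

\begin{setup}\label{setup global}
(Global) Let $(X,\Delta)$ be a klt pair, where $X$ is a normal quasi-projective variety of dimension $n\geq2$ and $\Delta$ is an effective $\Q$-divisor. Let $Z\subsetneq X$ be a non-empty connected projective closed subset. We assume that $N:=-(K_X+\Delta)$ is nef on $Z$.
\end{setup}

\begin{defin}
Let $I$ be a thickening of $Z$. Choose a projective birational morphism $\mu\colon Y\to X$ with $I\cO_Y=\cO_Y(-D)$ invertible, and set $J:=\cO_D(-D)$. We say that $I$ is \emph{nef} if $J$ is nef. For a $\Q$-Cartier divisor $\Lambda$ on $X$ and $0\leq j\leq n-1$, put
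\[
e_j(I;\Lambda):=J^j\cdot\Lambda^{n-1-j}\cdot D,\qquad e(I;\Lambda):=(J+\Lambda)^{n-1}\cdot D,\qquad e(I):=e(I;0).
\]
\end{defin}

By the projection formula, none of this depends on $\mu$. Taking $\mu$ to be the blowup of $I$ shows that everything is computed on $\Proj\bigoplus_k I^k/I^{k+1}$.

\begin{lemma}\label{independent}
Let $I$ and $I'$ be nef thickenings, and let $\Lambda$ be nef on $Z$. Then $e_j(I;\Lambda)>0$ if and only if $e_j(I';\Lambda)>0$, and likewise for $e(-;\Lambda)$.
\end{lemma}
\begin{proof}
Work on a common resolution, and choose $k$ with $D\leq kD'$. Then
\[
k^{j+1}e_j(I';\Lambda)-e_j(I;\Lambda)=\sum_{i=0}^j(kJ')^i\cdot J^{j-i}\cdot\Lambda^{n-1-j}\cdot(kD'-D)\geq0,
\]
since each term is an intersection of nef classes with an effective cycle. The first claim follows by symmetry. The second follows because $e$ is a positive combination of the non-negative numbers $e_j$.
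\end{proof}

\subsection{Formal Fibres}
By a \emph{contraction} we mean a projective morphism $f$ with $f_*\cO=\cO$.

\begin{defin}
We call $Z$ a \emph{formal fibre} if there is a complete local noetherian $\C$-algebra $(\fR,\m)$ with residue field $\C$, and a contraction $f\colon\fU\to\Spec\fR$ whose completion along the closed fibre is $\wX$.
\end{defin}

In this case $\fR=H^0(\wX,\cO)$, and $f$ is unique by \cite[5.4.1]{EGA}. Every closed point of $\fU$ lies on $Z$, where the complete local rings are those of $X$. Hence $\fU$ is normal and integral of dimension $n$. Writing $r:=\dim\fR\geq1$, the generic fibre $F$ has dimension $n-r$, and $f$ is birational exactly when $r=n$.

Line bundles on $\wX$ come from $\fU$. One which is nef on $Z$ is nef on $F$, so it is $f$-big if and only if its top self-intersection on $F$ is positive. This is automatic if $f$ is birational.

\begin{prop}\label{necessary}
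Suppose that $Z$ is a formal fibre. Then $Z$ has a nef thickening, and every nef thickening $I$ satisfies the following.
\begin{enumerate}
\item If $\Lambda$ is nef on $Z$, then $e(I;\Lambda)>0$ if and only if $\Lambda$ is $f$-big.
\item $e(I)>0$ if and only if $f$ is birational.
\item If $L$ is ample on $X$, then $\dim\fR=1+\max\{j\mid e_j(I;L)>0\}$.
\end{enumerate}
\end{prop}
\begin{proof}
The ideal $\m\cO_{\wX}$ is open, so it defines a thickening. Its conormal sheaf is globally generated, hence it is nef. By \ref{independent} we may assume that $I$ is this thickening.

By flattening, there is a projective birational morphism $V\to\Spec\fR$, with $V$ integral, such that $\m\cO_V=\cO_V(-Q)$ is invertible and the main component $g\colon\fU'\to V$ of $\fU\times_{\fR}V$ is flat. Put $H:=\cO_Q(-Q)$. Then $\dim Q=r-1$, and $H^{r-1}\cdot Q>0$ is the multiplicity of $\fR$. Our invariants may be computed using $D=g^{-1}(Q)$ and $J=g^*H$.

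By flatness, $\Lambda^{n-r}$ has the same degree $\lambda$ on every fibre of $g$. Thus
\[
e_{r-1}(I;\Lambda)=\lambda\,(H^{r-1}\cdot Q),\qquad e_j(I;\Lambda)=0\quad\text{for }j\geq r.
\]
This proves (3), and shows that $\lambda>0$ implies $e(I;\Lambda)>0$. Conversely, if $e(I;\Lambda)>0$ then $g^*H+\Lambda$ is big on some component $T$ of $D$. By flatness $T$ dominates a component of $Q$, and so $\Lambda$ is big on the general fibre of $g|_T$, which has dimension $n-r$. Since $\Lambda$ is nef on $D$, it follows that $\lambda>0$. This gives (1), and (2) is the case $\Lambda=0$.
\end{proof}

\subsection{Standard Results}
For ease of reference, we state these in the form in which they are used.

\begin{thm}\label{standard}
The following hold.
\begin{enumerate}
\item\label{Fujita} \textnormal{(Fujita \cite[1.4.35]{Laz})} If $L$ is ample on a projective scheme $D$, there is $a\geq1$ such that $H^i(D,\cO_D(aL)\otimes P)=0$ for all $i>0$ and all nef line bundles $P$.
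\item\label{KV} \textnormal{(Kawamata--Viehweg \cite[9.1.18, 9.1.22]{Laz})} Let $\pi\colon T\to S$ be a projective morphism with $T$ smooth. Let $M\sim_{\Q}K_T+B+H$ be a Cartier divisor, where $B$ is snc with coefficients in $[0,1)$, and $H$ is $\pi$-nef and $\pi$-big. Then $R^i\pi_*\cO_T(M)=0$ for $i>0$.
\item\label{Shokurov} \textnormal{(Shokurov \cite[3.4]{KM})} Let $T$ be smooth and projective, $J$ a nef Cartier divisor, and $B$ an snc $\Q$-divisor with coefficients less than one. If $kJ-K_T-B$ is ample for some $k>0$, then $H^0(T,\cO_T(kJ-\lfloor B\rfloor))\neq0$ for all $k\gg0$.
\item\label{mult} \textnormal{(\cite[9.5.13]{Laz})} Let $\fe$ be a non-zero ideal on a smooth variety $Y$, and $T$ a prime divisor over $Y$ whose centre contains $x$. Then $\ord_T\fe\leq A_Y(T)\cdot\mult_x\fe$.
\item\label{Skoda} \textnormal{(Skoda \cite[9.6.21, 9.6.39]{Laz})} For a non-zero ideal $\fa$ on an $n$-dimensional klt pair $(X,\Delta)$, the multiplier ideal $\mathcal{J}((X,\Delta);\fa^n)$ is contained in $\fa$.
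\end{enumerate}
\end{thm}

\section{Vanishing without a Base}\label{sec van}

In this section we prove \ref{vanishing intro}, together with the non-vanishing theorem that drives \S\ref{sec main}. Throughout, we are in the following situation.

\begin{setup}\label{setup smooth}
(Smooth) Let $Y$ be a smooth quasi-projective variety of dimension $n\geq2$, with a very ample divisor $L$. Let $D=\sum_{i=1}^{\rho}d_iD_i$, with all $d_i\geq 1$, be a divisor with connected projective support, such that $J:=\cO_D(-D)$ is nef. Let $M$ be a Cartier divisor, and $\Theta$ a $\Q$-divisor such that $\Supp\Theta\cup\Supp D$ is snc. We assume that
\[
\Lambda:=M-K_Y-\Theta\ \text{ is nef on }D,\qquad\text{and}\qquad(\Lambda+J)^{n-1}\cdot D>0.
\]
A prime divisor over $Y$ is \emph{vertical} if its centre lies in $D$, and \emph{horizontal} otherwise.
\end{setup}

\subsection{Approximate Sections}
The first step replaces Kodaira's lemma. It provides a section which is defined to an order far beyond its order of vanishing.

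\begin{lemma}\label{count}
Fix an integer $\kappa\geq1$. For all sufficiently large $m$ such that $m\Lambda$ is integral, the restriction map
\[
H^0\big(\cO_{\kappa mD}(m\Lambda-L)\big)\to H^0\big(\cO_{mD}(m\Lambda-L)\big)
\]
is non-zero.
\end{lemma}
\begin{proof}
Take $a$ as in \ref{standard}\eqref{Fujita}, and choose $A\in|(a+1)L|$ containing no $D_i$. Put $q:=\kappa m$ and $W:=H^0(\cO_{qD}(m\Lambda+aL))$. Filtering by the ideals $\cO_Y(-kD)$ gives graded pieces $\cO_D(m\Lambda+aL)\otimes J^k$, and these have no higher cohomology. So $W$ surjects onto $H^0(\cO_{mD}(m\Lambda+aL))$, which has dimension
\[
\sum_{k=0}^{m-1}\chi\big(\cO_D(m\Lambda+aL)\otimes J^k\big)=\frac{m^n}{(n-1)!}\int_0^1(\Lambda+xJ)^{n-1}\cdot D\;dx+O(m^{n-1}).
\]
The integrand is at least $x^{n-1}(\Lambda+J)^{n-1}\cdot D$, so the integral is positive.

Multiplication by the equation of $A$ identifies $H^0(\cO_{qD}(m\Lambda-L))$ with the subspace $W'\subset W$ of sections vanishing on $A\cap qD$. Since $\dim(A\cap D)=n-2$, the codimension of $W'$ is at most
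\[
\sum_{k=0}^{q-1}h^0\big(\cO_{A\cap D}(m\Lambda+aL)\otimes J^k\big)=O(m^{n-1}).
\]
For large $m$, some element of $W'$ therefore has non-zero restriction to $mD$.
\end{proof}

A priori, \ref{count} only controls the order of vanishing along one component. Connectedness spreads this control to every point.

\begin{prop}\label{approx}
There are integers $m,q\geq1$ and a section $s\in H^0(\cO_{qD}(m\Lambda-L))$ such that the ideal $\fe\subset\cO_Y$ of the zero scheme of $s$ in $qD$ satisfies $\mult_x\fe<q$ for all $x\in D$.
\end{prop}
\begin{proof}
Choose $c\geq1$ bounding all the numbers $\Lambda\cdot L^{n-2}\cdot D_i$ and $|D_i\cdot L^{n-2}\cdot D_i|$. Define $c_0:=\max d_i$ and $c_{k+1}:=c(1+c_k)$, and fix $\kappa>(\rho+1)c_\rho$. By \ref{count} there are $m$, $q=\kappa m$, and a section $s$ which is non-zero on $mD$. The ideal $\fe$ is generated by $\cO_Y(-qD)$ and the local lifts of $s$. Put $g_i:=\ord_{D_i}\fe$, so that $g_{i_0}<md_{i_0}$ for some $i_0$.

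Suppose that $g_i<qd_i$. Divide a local lift of $s$ by the equation of $\sum g_jD_j$, and restrict to $D_i$. The result is non-zero and independent of the lift, so it defines a section of $\cO_{D_i}(m\Lambda-L-\sum g_jD_j)$. Its zero divisor $Z_i$ satisfies
\begin{equation}\label{degree}
0\leq Z_i\cdot L^{n-2}\leq c(m+g_i)-\sum_{j\neq i}g_j\,(D_j\cdot L^{n-2}\cdot D_i).
\end{equation}
In particular $g_j\leq c(m+g_i)$ whenever $D_j$ meets $D_i$.

By induction, if $D_i$ is at distance $k$ from $D_{i_0}$ in the dual graph, then $g_i\leq c_km<q$. The graph is connected, so \eqref{degree} holds for every $i$, and both $g_i$ and $Z_i\cdot L^{n-2}$ are at most $c_\rho m$. As $L$ is very ample, the multiplicity of $Z_i$ at a point is at most its degree. Hence for $x\in D_i$,
\[
\mult_x\fe\leq\sum_jg_j+\mult_xZ_i\leq(\rho+1)c_\rho m<q.\qedhere
\]
\end{proof}

\subsection{The Perturbed Filtration}
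We now resolve $\fe$, and use it to perturb the $D$-adic filtration.

\begin{notation}
Let $\pi\colon Y'\to Y$ be a projective log resolution of $\fe$, $D$ and $\Theta$, which is an isomorphism outside $D$. Write
\[
\fe\cO_{Y'}=\cO_{Y'}(-G),\qquad D':=\pi^*D=\textstyle\sum d_TT,\qquad K_{Y'}+\Theta'=\pi^*(K_Y+\Theta).
\]
Let $\Sigma$ be the sum of $D_{\mathrm{red}}$ and the horizontal part of $\{\Theta\}$, so that $(Y,\Sigma)$ is log canonical. We call a component $T$ of $D'$ \emph{essential} if $A_{Y,\Sigma}(T)=0$.
\end{notation}

\begin{lemma}\label{perturb}
There are $\Q$-divisors $\Gamma=\sum\gamma_TT$, summed over the components of $D'$, with all $\gamma_T>0$ arbitrarily small, such that the following hold.
\begin{enumerate}
\item\label{p1} $-\Gamma$ is $\pi$-ample.
\item\label{p2} If $T$ is essential, then $(\pi^*\Lambda-\Gamma)|_T$ is ample.
\item\label{p3} If $T$ is not essential, then $\gamma_T<A_{Y,\Sigma}(T)$.
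\item\label{p4} For each $t\in\mathbb{R}$, at most one component of $D'$ has integer coefficient in
\[
\Theta_t:=\Theta'+\Gamma+tD'.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $T$ be essential. The horizontal coefficients of $\Sigma$ can be increased without losing log canonicity, so $T$ has order zero on the horizontal part of $\Sigma$. Thus $A_Y(T)=\ord_TD_{\mathrm{red}}\leq d_T$. By \ref{approx} and \ref{standard}\eqref{mult}, it follows that
\[
\ord_T\fe<qd_T.
\]
Therefore $\cO_{Y'}(-qD')\subset\cO_{Y'}(-G-T)$. So at each point of $T$ the ideal $\cO_{Y'}(-G)$ is generated by any local lift of $s$, and two lifts agree modulo $\cO_{Y'}(-G-T)$. In other words $s$ trivialises $\cO_T(\pi^*(m\Lambda-L)-G)$.

Choose an effective $\pi$-exceptional $\Q$-divisor $E$ such that $\pi^*L-E$ is ample. For rational $0<\delta<1/m$, put $\Gamma_0:=\delta(G+E)$. Since $-G$ is $\pi$-nef, $-\Gamma_0$ is $\pi$-ample. On an essential $T$,
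\[
(\pi^*\Lambda-\Gamma_0)|_T\equiv\big((1-\delta m)\pi^*\Lambda+\delta(\pi^*L-E)\big)|_T
\]
is ample. For small $\delta$, the divisor $\Gamma_0$ thus satisfies (1)--(3), which are open conditions on the coefficients. Condition (4) holds off a locally finite union of hyperplanes. So a small general increase of the coefficients of $\Gamma_0$ gives $\Gamma$.
\end{proof}

Fix such a $\Gamma$, small enough that $\lfloor\Theta'+\Gamma\rfloor=\lfloor\Theta'\rfloor$. For rational $t\geq0$, set
\[
\cF_t:=\cO_{Y'}(\pi^*M-\lfloor\Theta_t\rfloor).
\]
These sheaves decrease with $t$, and $\cF_{t+1}=\cF_t(-D')$. By the definition of $\Lambda$,
\begin{equation}\label{adjoint}
\pi^*M-\lfloor\Theta_t\rfloor=K_{Y'}+\{\Theta_t\}+(\pi^*\Lambda-\Gamma-tD').
\end{equation}
Hence $R^i\pi_*\cF_t=0$ for $i>0$, by \ref{perturb}\eqref{p1} and \ref{standard}\eqref{KV}. Since $(Y,\{\Theta\})$ is klt, we also have $\pi_*\cF_0=\cO_Y(M-\lfloor\Theta\rfloor)$.

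Write $\cF_{t^-}$ for $\cF_{t-\varepsilon}$ with $0<\varepsilon\ll1$, and call $t>0$ a \emph{jump} if $\cF_{t^-}\neq\cF_t$. At a jump, exactly one component $T$ of $D'$ has integer coefficient in $\Theta_t$, and
\[
\cG_t:=\cF_{t^-}/\cF_t=\cO_T(\pi^*M-\lfloor\Theta_t\rfloor+T).
\]

\begin{prop}\label{graded}
For every jump $t$, and all $i>0$, we have $H^i(\cG_t)=0$.
\end{prop}
\begin{proof}
If $T$ is essential, then $(\pi^*\Lambda-\Gamma-tD')|_T$ is ample, by \ref{perturb}\eqref{p2} and the nefness of $J$. The claim follows from \eqref{adjoint}, adjunction, and \ref{standard}\eqref{KV}.

Suppose that $T$ is not essential. We show that $\mathbf{R}\pi_*\cG_t=0$. As the higher direct images of $\cF_{t^-}$ and $\cF_t$ vanish, it is enough to prove that $\pi_*\cF_{t^-}=\pi_*\cF_t$. This is local on $Y$, so we may take $M=0$ and regard a local section of $\pi_*\cF_{t^-}$ as a rational function $h$.

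Along $D_i$, the order of $h$ is at least the coefficient of $\Theta+tD$ minus one. Along a horizontal prime divisor of $Y$, it is at least the coefficient of $\lfloor\Theta\rfloor$. That is, on $Y$,
\[
\operatorname{div}(h)\geq\Theta+tD-\Sigma.
\]
The coefficient of $T$ in $\Theta'$ is $\theta'_T=\ord_T\Theta+1-A_Y(T)$. Pulling back the above inequality, and using \ref{perturb}\eqref{p3}, gives
\[
\ord_Th\geq\theta'_T+td_T-1+A_{Y,\Sigma}(T)>(\theta'_T+\gamma_T+td_T)-1.
\]
The bracket is the coefficient of $T$ in $\Theta_t$, which is an integer. So $\ord_Th$ is at least this coefficient, and $h$ lies in $\pi_*\cF_t$.
\end{proof}

\subsection{Vanishing and Non-vanishing}
Both theorems now follow from the filtration. Taking $k=1$, $M=K_Y+\lceil\Lambda\rceil$ and $\Theta=\lceil\Lambda\rceil-\Lambda$ in the first gives \ref{vanishing intro}. We write $\wY$ and $\wY'$ for the completions along $D$ and $D'$.

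\begin{thm}\label{vanishing}
In the smooth setup of \ref{setup smooth}, for all $i>0$ and $k\geq1$,
\[
H^i\big(\cO_{kD}(M-\lfloor\Theta\rfloor)\big)=0.
\]
In particular $H^i(\wY,\cO(M-\lfloor\Theta\rfloor))=0$ for all $i>0$.
\end{thm}
\begin{proof}
The sheaf $\cF_0/\cF_k$ has a finite filtration with quotients $\cG_t$, so it has no higher cohomology by \ref{graded}. Its derived pushforward to $Y$ is $\cO_{kD}(M-\lfloor\Theta\rfloor)$.
\end{proof}

In the next statement, sections of $\cO(-\lfloor\Theta\rfloor)$ on $\wY$ are viewed as formal meromorphic functions, and their orders are taken in that sense.

\begin{thm}\label{nonvanishing}
In the smooth setup of \ref{setup smooth}, suppose further that $M=0$, and that the horizontal coefficients of $\Theta$ are less than one. Let $b\in\Q$, possibly negative, be the largest number such that $(Y,\Theta+bD)$ is log canonical. Then there are a vertical prime divisor $T$ over $Y$, an integer $k$, and $h\in H^0(\wY,\cO(-\lfloor\Theta\rfloor))$ such that
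\[
A_{Y,\Theta}(T)=b\cdot\ord_TD,\qquad\ord_Th=k\cdot\ord_TD,\qquad1\leq k\leq\max(-b,0)+n.
\]
\end{thm}
\begin{proof}
Let $k_0$ be the least positive integer with $k_0+b>0$, so $k_0\leq\max(-b,0)+1$. Let $t_0$ be the smallest real number for which a component $T$ of $D'$ has coefficient one in $\Theta_{t_0}$. By \ref{perturb}\eqref{p4}, all other coefficients of $\Theta_{t_0}$ are less than one.

The coefficients of $\Theta'+bD'$ are at most one, and at least one of them equals one. So if $\Gamma$ is small enough, then $T$ has coefficient one in $\Theta'+bD'$, and $t_0+k_0>0$. The former says that $A_{Y,\Theta}(T)=bd_T$. It also shows that $T$ is essential, since $\Theta+bD\leq\Sigma$.

Put $B_T:=(\Theta_{t_0}-T)|_T$. For each integer $k\geq k_0$, the number $t_0+k$ is a jump, and
\[
\cG_{t_0+k}=\cO_T(kJ-\lfloor B_T\rfloor),\qquad kJ-K_T-B_T\equiv(\pi^*\Lambda-\Gamma)|_T+(t_0+k)J.
\]
The last class is ample, so by \ref{standard}\eqref{Shokurov} we have $h^0(\cG_{t_0+k})\neq0$ for $k\gg0$. By \ref{graded}, for $k\geq k_0$ this dimension equals $\chi(\cG_{t_0+k})$, a polynomial in $k$ of degree at most $n-1$. Hence it is non-zero for some $k_0\leq k\leq k_0+n-1$.

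For this $k$, put $t=t_0+k$. By \ref{graded}, a non-zero section of $\cG_t$ lifts across each later jump, and so lifts to
\[
h\in H^0(\wY',\cF_{t^-})\subset H^0(\wY',\cF_0)=H^0(\wY,\cO(-\lfloor\Theta\rfloor)).
\]
The coefficient of $T$ in $\Theta_t$ is $1+kd_T$, and $h$ has non-zero image in $\cG_t$. Thus $\ord_Th=kd_T$.
\end{proof}

\section{The Contraction Criterion}\label{sec main}

We return to the global setup of \ref{setup global}. We first show that $Z$ is cut out by formal functions, and then pass from these functions to a morphism.

\subsection{Constructing Functions}
Since $Z$ is connected and projective, each element of $H^0(\wX,\cO)$ is constant on $Z$. Write $\m$ for the ideal of those which vanish there.

\begin{thm}\label{functions}
In the global setup of \ref{setup global}, let $I$ be a nef thickening with $e(I;N)>0$, and put $\ell:=4^nn$. Then $I^{\ell}\cO_{\wX}\subset\m\cO_{\wX}$.
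\end{thm}
\begin{proof}
The ideal $\m\cO_{\wX}+I^{\ell+1}\cO_{\wX}$ is open, so it comes from a thickening $\fa\subset\cO_X$. By Nakayama's lemma, it suffices to prove that $I^\ell\subset\fa$.

Let $\mu\colon Y\to X$ be a projective log resolution of $(X,\Delta)$, $I$ and $\fa$, and write
\[
K_Y+B=\mu^*(K_X+\Delta),\qquad I\cO_Y=\cO_Y(-D),\qquad\fa\cO_Y=\cO_Y(-P).
\]
As $X$ is normal, $D$ is connected. The line bundle $\cO_D(-P)$ is a quotient of a direct sum of $J^{\ell+1}$ and copies of $\cO_D$, so it is nef. Hence for rational $c\geq0$, the divisor
\[
-K_Y-(B+cP)=\mu^*N-cP
\]
is nef on $D$, and $(\mu^*N-cP+J)^{n-1}\cdot D\geq e(I;N)>0$. The pair $(X,\Delta)$ is klt and $P$ is vertical, so \ref{nonvanishing} applies with $\Theta=B+cP$.

For a vertical prime divisor $T$ over $Y$, put
\[
a(T):=\frac{A_{X,\Delta}(T)}{\ord_TI},\qquad p(T):=\frac{\ord_T\fa}{\ord_TI}.
\]
The threshold in \ref{nonvanishing} is then $b(c)=\min_T\big(a(T)-c\,p(T)\big)$. Set $\beta(c):=\max(-b(c),0)$, so that $\beta(0)=0$. We claim that
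\begin{equation}\label{doubling}
\beta(c+\tfrac12)\leq2\beta(c)+n.
\end{equation}

Write $b=b(c+\frac12)$, which we may assume to be negative. Take $T$, $k$ and $h$ from \ref{nonvanishing}, for $\Theta=B+(c+\frac12)P$. The divisor $-\lfloor B\rfloor$ is effective and $\mu$-exceptional, so $\mu_*\cO_Y(-\lfloor B\rfloor)=\cO_X$. Since $\Theta\geq B$, the theorem on formal functions shows that $h\in H^0(\wX,\cO)$.

Now $\ord_Th>0$, so $h$ vanishes at a point of $Z$, and therefore $h\in\m$. It follows that $\ord_T\fa\leq\ord_Th$, that is $p(T)\leq k\leq-b+n$. Consequently
\[
b=\big(a(T)-c\,p(T)\big)-\tfrac12p(T)\geq-\beta(c)-\tfrac12(-b+n),
\]
which rearranges to \eqref{doubling}.

Applying \eqref{doubling} a total of $2n$ times gives $\beta(n)\leq(4^n-1)n<\ell$. Hence
\[
\ord_T(I^\ell)+A_{X,\Delta}(T)>n\cdot\ord_T\fa
\]
for every vertical $T$. The same holds for horizontal $T$, where $\ord_T\fa=0$. Thus $I^\ell$ lies in $\mathcal{J}((X,\Delta);\fa^n)$, and so in $\fa$ by \ref{standard}\eqref{Skoda}.
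\end{proof}

\subsection{The Contraction Criterion}
An \emph{\'etale neighbourhood} of $Z$ is an \'etale morphism $U\to X$, together with a closed subset of $U$ which maps isomorphically onto $Z$. We denote this subset also by $Z$. Near $Z$, such a morphism is an isomorphism in the classical topology.

\begin{thm}\label{main}
In the global setup of \ref{setup global}, the following are equivalent.
\begin{enumerate}
\item $Z$ has a nef thickening $I$ with $e(I;N)>0$.
\item $Z$ is a formal fibre, and $N$ is relatively big.
\item There are an \'etale neighbourhood $U$ of $Z$, and a contraction $f\colon U\to V$ to a variety, such that $Z$ is a set-theoretic fibre of $f$, and $N$ is $f$-big.
\end{enumerate}
When these hold, $\mathbf{R}f_*\cO_U=\cO_V$ near $f(Z)$, and $f$ is birational if and only if $e(I)>0$.
\end{thm}
\begin{proof}
Completing at $f(Z)$ gives (3)$\Rightarrow$(2), and (2)$\Rightarrow$(1) is \ref{necessary}.

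(1)$\Rightarrow$(2) Choose $h_1,\dots,h_p\in\m$ generating $\m\cO_{\wX}$. By \ref{functions} they generate an ideal of definition, so they define an adic morphism $\wX\to\Spf\C[[x_1,\dots,x_p]]$. Its closed fibre is projective, and $\wX$ carries a line bundle which is ample on it. By \cite[5.4.5]{EGA}, $\wX$ is the completion of a projective scheme $\fU$ over $\C[[x_1,\dots,x_p]]$. Since $Z$ is connected, Stein factorisation exhibits $Z$ as a formal fibre. Then $N$ is relatively big by \ref{necessary}.

(2)$\Rightarrow$(3) Choose a Noether normalisation $S=\C[[t_1,\dots,t_r]]\subset\fR$. The open ideal $(t)\cO_{\wX}$ comes from a thickening $\fc\subset\cO_X$. By \cite[5.4.1]{EGA}, the natural map $\wX\to X$ extends to a morphism $\fU\to X$.

These data descend to a finitely generated $\C[t]$-subalgebra $S_0\subset S$, giving a projective $S_0$-scheme $U_0$ with a morphism to $X$. The generic fibre of $U_0$ has dimension $n-r$, so by semicontinuity all its fibres have dimension at least $n-r$. Let $S^h$ be the henselisation of $\C[t]$ at the origin. By Artin approximation \cite[1.10]{Artin69}, there is a $\C[t]$-algebra map $S_0\to S^h$ which agrees with the inclusion $S_0\subset S$ modulo $(t)^2$. Put $U^h:=U_0\times_{S_0}S^h$. Then $\dim U^h\geq n$, and $U^h\to X$ coincides with $\fU\to X$ modulo $(t)^2$.

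By Nakayama's lemma $\fc\cO_{U^h}=(t)\cO_{U^h}$, and the subscheme defined by this ideal maps isomorphically to the one defined by $\fc$. So the completion of $U^h$ along its closed fibre is a closed formal subscheme of $\wX$. It has dimension at least $n$ at some closed point. The complete local rings of $X$ are domains of dimension $n$, so its ideal vanishes at that point. The support of this ideal is open and closed in $Z$, so the ideal is zero. Hence $U^h\to X$ induces isomorphisms of complete local rings along $Z$.

Now spread $U^h$ out to a projective scheme $U$ over an \'etale neighbourhood of the origin in $\mathbb{A}^r$. After shrinking the base, $U\to X$ is \'etale. Keeping the component which contains $Z$, Stein factorisation gives $f\colon U\to V$. Its completion at $f(Z)$ is $\fU\to\Spec\fR$ by uniqueness, so $N$ is $f$-big.

For the final assertions, take $\mu\colon Y\to X$ and $B$ as in the proof of \ref{functions}. By \ref{standard}\eqref{KV} we have $\mathbf{R}\mu_*\cO_Y(-\lfloor B\rfloor)=\cO_X$. Applying \ref{vanishing} with $M=0$ and $\Theta=B$ gives $H^i(\wX,\cO)=0$ for $i>0$, so $R^if_*\cO_U$ vanishes near $f(Z)$. The statement on birationality is \ref{necessary}.
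\end{proof}

The birational case needs no mention of $N$ in the inequality. It applies in particular when $N$ is numerically trivial on $Z$.

\begin{cor}\label{birational}
In the global setup of \ref{setup global}, $Z$ is a fibre of a birational contraction of an \'etale neighbourhood if and only if it has a nef thickening with $e(I)>0$.
\end{cor}
\begin{proof}
Since $J$ and $N$ are nef, $e(I;N)\geq e(I)$. Now apply \ref{main} and \ref{necessary}.
\end{proof}

The thickening exhibited in \ref{necessary} has globally generated conormal sheaf. So \ref{main} and \ref{birational} remain true if `nef thickening' is read as `thickening with $I/I^2$ nef'.

\section{Infinitesimal Consequences}\label{sec def}

The criterion involves only a finite-order neighbourhood of $Z$. In this section we record what that implies, first for the neighbourhood itself and then for deformations.

\subsection{Finite Determinacy}
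The non-isomorphism locus of a contraction can change when $X$ is perturbed to arbitrarily high order, as it does for Reid's pagodas \cite{Reid}. The existence of the contraction cannot.

\begin{cor}
Let $(X,\Delta,Z)$ and $(X',\Delta',Z')$ be as in \ref{setup global}, with $X$ and $X'$ smooth of the same dimension. Suppose that $Z$ satisfies the conditions of \ref{main}, and let $I$ be the ideal of the scheme-theoretic fibre. Suppose that $I'$ is a thickening of $Z'$, and that there is an isomorphism $V(I^2)\cong V(I'^2)$ which identifies $I$ with $I'$, and the numerical class of $N$ with that of $N'$. Then $Z'$ satisfies the conditions of \ref{main}, over a base of the same dimension.
\end{cor}
\begin{proof}
At each closed point, $I^2$ lies in the square of the maximal ideal. So the given isomorphism lifts to an isomorphism of the complete local rings of $X$ and $X'$, taking $I$ to $I'$. Hence $\Sym(I/I^2)\cong\Sym(I'/I'^2)$ descends to an isomorphism $\bigoplus I^k/I^{k+1}\cong\bigoplus I'^k/I'^{k+1}$. Thus $I'$ is nef, with the same invariants as $I$, and we conclude by \ref{main} and \ref{necessary}.
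\end{proof}

\subsection{Noncommutative Deformations}
When $Z$ is a curve, \ref{main} supplies the morphism that is assumed in \cite{DW}. The results there can therefore be applied under a purely numerical hypothesis.

\begin{cor}
In the global setup of \ref{setup global}, suppose that $\dim Z=1$, and that $Z$ has a nef thickening with $e(I)>0$. Then the components $C_i$ of $Z$ are smooth rational curves, and the following hold.
\begin{enumerate}
\item The noncommutative deformations of $\{\cO_{C_i}(-1)\}$ are prorepresented by an algebra $\CA$ which is module-finite over the commutative noetherian ring $\fR=H^0(\wX,\cO)$.
\item The dimension of $\Supp_{\fR}\CA$ equals that of the non-isomorphism locus of $f$ at $f(Z)$. In particular it is at most $n-2$.
\end{enumerate}
\end{cor}
\begin{proof}
By \ref{main}, after shrinking $V$ we have a projective birational morphism $f\colon U\to V$ of normal varieties, with $\mathbf{R}f_*\cO_U=\cO_V$ and fibres of dimension at most one. Since $U$ and $X$ have the same completion along $Z$, the deformation functors on $U$ and on $X$ agree. The claims are then \cite[1.1--1.3]{DW}, together with the fact that $f$ is an isomorphism over the codimension one points of the normal variety $V$.
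\end{proof}

\section{Examples}\label{sec ex}

We first apply the criterion in three situations, and then show that each of its hypotheses is needed.

\subsection{First Examples}

\begin{example}[Surfaces]
Let $Z$ be a connected union of $(-2)$-curves on a smooth surface. A cycle $D$ with support $Z$ defines a nef thickening when $D\cdot C\leq0$ for each component $C$, and its multiplicity is $-D^2$. Such a cycle with $D^2<0$ exists precisely when the intersection matrix is negative definite. So \ref{birational} recovers the ADE criterion.
\end{example}

\begin{example}[A non-reduced thickening]
Fix any $\varphi\in\C[a^{\pm1},v_2]$. In the manner of \cite{BW}, let $X$ be obtained by gluing two copies of $\mathbb{A}^3$ along
\[
(b,w_2,w_1)=\big(a^{-1},\ a^{-1}v_2,\ a^3v_1+av_2^2+v_2^3\varphi\big),
\]
and let $Z\cong\PP^1$ be the curve $v_1=v_2=0$, with ideal $I_Z$. Its conormal bundle is $\cO(-1)\oplus\cO(3)$, so $K_X\cdot Z=0$ and $I_Z$ is not nef.

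Consider instead $I=(v_1,v_2^2)=(w_1,w_2^2)$. The bundle $I/II_Z$ on $Z$ has rank two and degree one. In it $v_1=b^3w_1-w_2^2$, so $v_1$ is a nowhere vanishing section, and the bundle is $\cO\oplus\cO(1)$. Thus $I$ is nef. Since $I$ defines a local complete intersection of generic length two, $e(I)=2$. By \ref{birational}, $Z$ is a fibre of a birational contraction, whatever $\varphi$ may be. When $\varphi=0$ the curve moves in the family $v_2=ya$, $v_1=-y^2$, so no thickening is ample and the classical criterion does not apply.
\end{example}

\begin{example}[Degenerate Fano fibres]
In the setup of \ref{setup global}, let $D$ be an effective Cartier divisor with support $Z$, such that $\cO_D(D)$ is numerically trivial. Suppose that $N$ is big on at least one component of $Z$. Then $e(\cO_X(-D);N)=N^{n-1}\cdot D>0$. By \ref{main} and \ref{necessary}, $Z$ is a fibre of a contraction to a curve. In particular some divisor supported on $Z$ moves, although we have assumed nothing about the obstructions to deforming $D$.
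\end{example}

\subsection{Failure without the Hypotheses}
In each example below, $X=\Tot(\mathcal{V})$ for a rank two bundle $\mathcal{V}$ on a smooth curve $Z$, and $I$ is the ideal of the zero section. Then
\[
e(I)=-\deg\mathcal{V},\qquad H^0(\wX,\cO)=\prod_{k\geq0}H^0(Z,\Sym^k\mathcal{V}^*).
\]
Suppose that $\mathcal{V}$ has a line bundle summand $P$ with $H^0(P^{-k})=0$ for all $k>0$. Then every function in $\m$ vanishes on the surface $\Tot(P)$, so $Z$ is not a formal fibre.

\begin{example}[The thickening must be nef]\label{fail 1}
Take $\mathcal{V}=\cO(1)\oplus\cO(-3)$ on $\PP^1$. Then $K_X$ is trivial and $e(I)=2$, but $Z$ is not a formal fibre.
\end{example}

\begin{example}[The multiplicity must be positive]\label{fail 2}
Let $P$ be a non-torsion line bundle of degree zero on an elliptic curve, and take $\mathcal{V}=P\oplus P^{-1}$. Then $K_X$ is trivial and $I$ is nef, with $e(I)=0$. Again $Z$ is not a formal fibre, even of a fibration.
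\end{example}

\begin{example}[$N$ must be nef, and the pair klt]\label{fail 3}
With $P$ as in \ref{fail 2} and $A$ ample, take $\mathcal{V}=P\oplus A^{-1}$. Now $I$ is nef and $e(I)=\deg A>0$, yet $Z$ is not a formal fibre. If $\Delta=0$, the hypothesis which fails is nefness of $N$, since $K_X\cdot Z=\deg A$. If instead $\Delta=\Tot(P)$, then $N\cdot Z=0$ and $(X,\Delta)$ is purely log terminal, so only the klt condition fails.
\end{example}

\end{document}
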